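\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\title{A Tits alternative for polynomial maps of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely generated semigroup of dominant polynomial self-maps of $\bC^2$ has polynomially bounded growth unless it contains a nonabelian free semigroup. The maps need not be proper, and need not extend to a common compactification. If nondominant maps are allowed, intermediate growth can occur. We show that the growth is then at most $\exp(n^\gamma)$ for some $\gamma<1$, again unless there is a nonabelian free semigroup.
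\end{abstract}

\maketitle

\section{Introduction}

Tits \cite{Tits} proved that a finitely generated linear group with no nonabelian free subgroup is virtually solvable. The counterpart for semigroups is due to Okni\'nski and Salwa \cite{OS}: a finitely generated semigroup of invertible matrices with no nonabelian free subsemigroup generates a virtually nilpotent group, and so grows polynomially. Bell, Huang, Peng, and Tucker \cite{BHPT} established the same growth dichotomy for semigroups of rational functions over $\bC$, and asked about higher dimensions. Beaumont made their result uniform \cite{Be1} and obtained a version without finite generation \cite{Be2}.

In dimension two, the Tits alternative is known for groups of polynomial automorphisms \cite{Lamy} and for finitely generated groups of birational maps \cite{Cantat}. The closest result for noninvertible maps is that of Y.~Zhang \cite[Theorem 1.7]{Zhang}. He proves the growth dichotomy for semigroups of polynomial maps of $\bC^2$ that all extend to endomorphisms of $\bP^2$. We remove this hypothesis.

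\begin{thm}\label{main}
Let $\cS$ be a finitely generated semigroup of dominant polynomial maps $\bC^2\to\bC^2$. If $\cS$ contains no nonabelian free semigroup, then $\cS$ has polynomially bounded growth.
\end{thm}

Thus the generators may be any mixture of H\'enon maps, skew products, regular endomorphisms, and maps that contract curves or fail to be proper. The theorem holds over every field of characteristic $0$, since a finitely generated subfield embeds in $\bC$.

Theorem \ref{main} contains the one-dimensional theorem \cite[Theorem 1.1]{BHPT}. Indeed, lift finitely many nonconstant rational functions to homogeneous maps of $\bC^2$ with resultant $1$. Compositions again have resultant $1$, so two of them lying over the same rational function differ by a root of unity in a fixed finitely generated field. The projection therefore has bounded fibers, and both alternatives descend. This is not a new proof of that theorem, because we use \cite[Theorem 1.3]{BHPT}.

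Theorem \ref{main} fails for nondominant maps, even linear ones (Example \ref{ex}). The following statement holds with no hypothesis on the maps.

\begin{thm}\label{all}
Let $\cS$ be a finitely generated semigroup of polynomial maps $\bC^2\to\bC^2$. If $\cS$ contains no nonabelian free semigroup, then there is $\gamma<1$ such that, for all large $n$, words of length at most $n$ represent at most $\exp(n^\gamma)$ elements. In particular, $\cS$ has exponential growth if and only if it contains a nonabelian free semigroup.
\end{thm}

The arguments of \cite{BHPT} and \cite{Zhang} rest on canonical heights and equilibrium measures of polarized maps, and a general polynomial map is not polarized. We work at infinity instead. We use the valuative tree of Favre and Jonsson \cite{FJ07,FJ11} and the action on infinite-dimensional hyperbolic space studied in \cite{BFJ,Cantat}. We show that a large subsemigroup of $\cS$ fixes a valuation or a point at infinity, and we put all of its elements in normal form at once. This gives a linear representation with bounded fibers. The normal form in Lemma \ref{rigid} is Favre's \cite{Favre} in the case of one germ. The idea of proving freeness from a lowest order term in a B\"ottcher coordinate comes from Jiang and Zieve \cite{JZ}; see also \cite[Section 5]{BHPT} and \cite{Hindes}. The main difficulty is that $\cS$ is not left cancellative, and its elements need not share an eigenvaluation. Propositions \ref{transfer} and \ref{absorb} deal with this.

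The paper is arranged as follows. Section \ref{prelim} contains a ping-pong lemma and a criterion for polynomial growth. In Section \ref{normal} we treat semigroups that fix a point or a valuation at infinity, and semigroups of skew products. We prove Theorem \ref{main} in Section \ref{main-sec} and Theorem \ref{all} in Section \ref{all-sec}. Section \ref{further} lists cases that we have not been able to settle.

\section{Preliminaries}\label{prelim}

We write $fg$ for $f\circ g$. Given generators of $\cS$, let $\cS^{\le n}$ be the set of elements represented by words of length at most $n$. The growth is \emph{polynomially bounded} if $|\cS^{\le n}|=O(n^C)$ for some $C$. A \emph{free pair} is a pair of elements that freely generate a free semigroup. Having no free pair passes to subsemigroups and to homomorphic images.

If $a,b$ is not a free pair, then two distinct words in $a,b$ \emph{of the same length} are equal. Indeed, a relation $u=v$ with $u$ shorter than $v$ gives $uxv=vxu$, and these are distinct words for a suitable letter $x$. We call $T$ \emph{right Ore} if $aT\cap bT\ne\emptyset$ for all $a,b\in T$; then any finitely many elements have a common right multiple. Cancelling a common prefix shows that a cancellative semigroup with no free pair is right Ore.

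Let $\lambda_2(h)$ be the topological degree of a dominant map $h$. Dominant maps are right cancellative, and $s\mapsto hs$ is at most $\lambda_2(h)$-to-one on dominant maps.

Throughout, $k\subset\bC$ is a finitely generated field containing the coefficients of our maps. We enlarge it whenever we choose finitely many points or algebraic coordinates. It contains only finitely many roots of unity. We fix a homomorphism $\ell:k^*\to(\bC,+)$ whose kernel consists of these roots.

\begin{thm}[\cite{OS,Wolf}]\label{OS}
A finitely generated subsemigroup of $\GL_N(\bC)$ with no free pair generates a virtually nilpotent group. Such a group has polynomially bounded growth.
\end{thm}

\subsection{A ping-pong lemma}
If a map $u$ fixes $y_0$, its \emph{basin} is the set of points having a neighborhood on which $u^n\to y_0$ uniformly.

\begin{lem}\label{ping}
Let a semigroup $T$ with no free pair act, on the left or the right, by continuous injections of a metric space. Let $u\in T$ fix $y_0$, and let $s\in T$. If $y_0$ and $s(y_0)$ lie in the basin of $u$, then $s(y_0)=y_0$.

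In particular, if the space is complete and some element is a strict contraction, then $T$ has a common fixed point. The same holds if $T$ acts by homeomorphisms and the inverse of some element is a strict contraction.
\end{lem}

\begin{proof}
If $s(y_0)\neq y_0$, take small disjoint neighborhoods $B_0\ni y_0$ and $B_1\ni s(y_0)$ with $s(B_0)\subset B_1$. For large $n$, the injections $u^n$ and $s\circ u^n$ send $B_0\cup B_1$ into $B_0$ and $B_1$ respectively, so they form a free pair. For the last assertion, let $T$ act on the other side through inverses.
\end{proof}

\subsection{Narrow semigroups and large subsemigroups}
We call $T$ \emph{narrow} if there is a homomorphism $\rho:T\to\GL_N(\bC)$ with fibers of bounded cardinality. Here are two examples.
\begin{itemize}
\item A semigroup of dominant polynomial maps of bounded degree is narrow. It acts faithfully on the finite-dimensional span of $x,y$ and their pullbacks.
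\item A semigroup of \emph{monomial maps} $(c_1z^aw^b,c_2z^cw^d)$, with $c_i\in k^*$ and invertible exponent matrix $M$, is narrow. Send such a map to the affine map $\xi\mapsto M\xi+(\ell(c_1),\ell(c_2))$.
\end{itemize}

\begin{lem}\label{multiple}
If $T$ is narrow and has no free pair, then there is $D$ such that, among any $m$ elements of $T$, at least $m/D$ have a common right multiple.
\end{lem}

\begin{proof}
Since $\rho(T)$ is right Ore, given $a_1,\dots,a_m$ there are $t_i\in T$ such that all $a_it_i$ lie in one fiber of $\rho$.
\end{proof}

A subsemigroup $T\subset\cS$ has \emph{finite index} if there is a finite set $F\subset\cS$ such that each $s\in\cS$ satisfies $hs\in T$ for some $h\in F$. We call $T$ \emph{large} if there is $D$ with the following property. For every finite $B\subset\cS$ there is $F\subset\cS$ such that
\begin{enumerate}
\item[(L1)] $|F|\le D$, and left multiplication by each $h\in F$ is at most $D$-to-one on $\cS$;
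\item[(L2)] for each $s\in B$ there are $h\in F$ and $t\in T$ with $hst\in T$.
\end{enumerate}
For dominant maps, a subsemigroup of finite index is large. We never assume that $T$ is finitely generated.

\begin{prop}\label{transfer}
Let $\cS$ be a finitely generated semigroup of dominant polynomial maps with no free pair. If $\cS$ has a large narrow subsemigroup $T$, then $\cS$ has polynomially bounded growth.
\end{prop}

\begin{proof}
We first arrange that $T$ is right Ore. By Lemma \ref{multiple} there is a family of pairwise disjoint right ideals $t_1T,\dots,t_jT$ with $j$ maximal. Put $T'=t_1T$. If $a,b\in T'$, then $at_1T$ meets $bt_1T$ by maximality, so $T'$ is right Ore. It is also large: if $h(st_1)t\in T$, then $(t_1h)s(t_1t)\in T'$. We replace $T$ by $T'$.

Now write $s\approx s'$ if $sT\cap s'T\ne\emptyset$. This is an equivalence relation on $\cS$, preserved by left multiplication. It has at most $D^2$ classes. To see this, let $s_1,\dots,s_m$ be inequivalent, with $hs_it_i\in T$ for one and the same $h\in F$. Multiplying on the right, we may assume that all $hs_it_i$ are equal. The $s_it_i$ are distinct, so $m\le D$.

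Next we claim that
\begin{equation}\label{cancel}
u\in\cS,\quad t,t'\in T,\quad ut=ut'\quad\Longrightarrow\quad\rho(t)=\rho(t').
\end{equation}
Choose $h\in\cS$ and $t_0\in T$ with $a=hut_0\in T$. Choose $b,c,c'\in T$ with $tb=t_0c$ and $t'b=t_0c'$. Then $ac=ac'$, so $\rho(c)=\rho(c')$, and \eqref{cancel} follows.

Pick a representative $u_o$ of each class $o$. For $s\in o$, write $st=u_ot'$ with $t,t'\in T$, and set $\gamma(s)=\rho(t')\rho(t)^{-1}$. By \eqref{cancel} and the Ore condition, $\gamma(s)$ is well defined and
\[
\gamma(gs)=\gamma(gu_o)\gamma(s)\qquad(g\in\cS,\ s\in o).
\]
So $\gamma(\cS^{\le n})$ lies in the ball of radius $n$ of the group generated by the finitely many elements $\gamma(g)$ and $\gamma(gu_o)$, where $g$ runs over the generators. This group lies in one generated by finitely many elements of $\rho(T)$. It has polynomial growth by Theorem \ref{OS}.

Finally, suppose $s_1,\dots,s_m\in o$ are distinct and have the same image under $\gamma$. We can write $s_it=u_ot_i$ with one $t$ for all $i$. The $t_i$ are distinct by right cancellation, and they lie in one fiber of $\rho$. Hence $m$ is bounded.
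\end{proof}

\section{Normal forms}\label{normal}

\emph{All semigroups in this section are assumed to have no free pair.} In a word of length $n$, we number the positions $0,\dots,n-1$ from the right.

\subsection{Superattracting germs}

\begin{lem}\label{triangular}
Let $T$ be a semigroup of formal maps
\[
(z,w)\mapsto(\zeta z^d,\ cz^mw+P(z)),\qquad \zeta,c\in k^*,\ d\ge1,\ m\in\bZ,\ P\in k((z)),
\]
containing an element $u$ with $d>1$. Then $T$ is narrow.
\end{lem}

\begin{proof}
The semigroup acts on $\bR$ by $t\mapsto(t+m)/d$. By Lemma \ref{ping} there is $\kappa$ with $m=\kappa(d-1)$ for all elements. Let $\pi$ be the coefficient of $z^{\kappa d}$ in $P$; it is $0$ if $\kappa\notin\bZ$. Replacing $P$ by $\pi z^{\kappa d}$ is a homomorphism. If $\kappa\in\bZ$, the resulting map acts on $\eta=w/z^\kappa$ by $\eta\mapsto\zeta^{-\kappa}(c\eta+\pi)$. Combining this action with the monomial map $(\zeta z^d,cz^mw)$, we see that it suffices to show that $\zeta,d,c,\pi$ determine the element.

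Suppose $s\neq s'$ share these data. Replacing them by $su$ and $s'u$, we may assume $d>1$. Then $P-P'$ has order $j\ne\kappa d$. The second coordinates of two words of length $n$ in $s,s'$ differ by a sum with one term for each position $i$ where the words differ. That term has order
\[
jd^i+m(d^{i+1}+\dots+d^{n-1})=\kappa d^n+(j-\kappa d)d^i .
\]
These orders are distinct, so $s,s'$ is a free pair, a contradiction.
\end{proof}

\begin{lem}\label{rigid}
Let $\fm=(z,w)\subset k[[z,w]]$. Let $T$ be a semigroup of formal germs $s$ fixing the origin, such that $s^*z$ is $z^{d}$ times a unit, with $d=d(s)$, and the Jacobian of $s$ is a power of $z$ times a unit. Suppose that some element satisfies $s^*\fm\subset(z)$ and that some element has $d>1$. Then $T$ is narrow.
\end{lem}

\begin{proof}
A product $u$ of these two elements satisfies $u^*\fm\subset\fm^2$. Let $s$ act on $z(1+\fm)$ by sending $z'$ to the element whose $d$-th power is a constant multiple of $s^*z'$. This is a right action by injections, and $u$ is an $\fm$-adic contraction. By Lemma \ref{ping} we may choose $z$ so that $s^*z=\zeta z^d$ for all $s$.

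Now let $s$ act on $(1+\fm)\,dz\wedge dw$ by pullback, followed by division by the appropriate constant times a power of $z$. Again there is a common fixed point. Integrating in $w$, we may choose $w$ so that it is $dz\wedge dw$. Then $\partial(s^*w)/\partial w=cz^m$ for every $s$, and Lemma \ref{triangular} applies.
\end{proof}

\subsection{Fibered monomial maps}

\begin{lem}\label{onedim}
Let $\Phi\subset k(y)$ be a semigroup of nonconstant rational functions, not all of degree $1$. There is a point $y_0\in\bP^1$ whose stabilizer has finite index in $\Phi$, and which is repelling for every element of degree greater than $1$ in the stabilizer.
\end{lem}

\begin{proof}
By \cite[Theorem 1.3 and Corollary 3.5]{BHPT}, all elements of degree greater than $1$ have the same set of preperiodic points and the same measure of maximal entropy $\mu$. Fix such an element $\varphi$. Every $\psi\in\Phi$ preserves the set of preperiodic points, since $\psi\varphi$ and $\varphi$ map it onto itself. Take a repelling periodic point $x$ of $\varphi$, and enlarge $k$ so that $x\in\bP^1(k)$. Only finitely many preperiodic points lie in $\bP^1(k)$ \cite[Theorem 3.4]{BHPT}, so $\Phi x$ is finite. Choose $y_0$ in a minimal nonempty invariant subset of $\Phi x$. Its stabilizer has finite index, and $y_0=\psi(x)$ for some $\psi\in\Phi$ of degree greater than $1$.

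As $x$ is repelling, $\mu(B(x,r))\ge r^C$ for some $C$ and all small $r$. As $\psi$ is Lipschitz and $\psi_*\mu=\mu$, a bound of the same form holds at $y_0$. Let $\chi\in\Phi$ have degree $d>1$ and fix $y_0$. Then $y_0$ is not attracting, since it lies in the support of $\mu$. Suppose $|\chi'(y_0)|=1$. For every $\varepsilon>0$ there is $r_0>0$ such that $\chi^n$ is injective on $B(y_0,r_0e^{-\varepsilon n})$ for all $n$. This ball then has mass at most $d^{-n}$, which is impossible for small $\varepsilon$.
\end{proof}

\begin{lem}\label{fibered}
Let $T$ be a semigroup of maps $(y,t)\mapsto(\varphi(y),c(y)t^e)$, where $\varphi\in k(y)$ is nonconstant, $c\in k(y)^*$, and $e\ge1$. If some element has $e>1$, then $T$ has a narrow subsemigroup of finite index.
\end{lem}

\begin{proof}
\textbf{Case I. Every $\varphi$ has degree $1$.} We show that the homomorphism $s\mapsto(\varphi,e)\in\PGL_2(\bC)\times\bC^*$ has bounded fibers. Let $s,s'$ have the same image, and put $r=c'/c$. It suffices to show that $r$ is a root of unity. Multiplying on the right, we may assume $e>1$. A relation of length $n$ gives
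\[
\prod_{i=0}^{n-1}(r\circ\varphi^i)^{\varepsilon_ie^{n-1-i}}=1,
\]
with $\varepsilon_i\in\{0,\pm1\}$ not all zero. The functions $r\circ\varphi^i$ all have the same degree, and the first nonzero exponent exceeds the sum of the others in absolute value. Hence $r$ is constant, and then it is a root of unity.

\textbf{Case II. Some $\varphi$ has degree greater than $1$.} Apply Lemma \ref{onedim}, take $y_0=0$, and pass to the stabilizer. It contains an element $u$ with $a_u=\varphi_u'(0)$ of modulus greater than $1$. Every element has $a=\varphi'(0)\ne0$, since $0$ is repelling for $\varphi\varphi_u$.

Suppose that every $\varphi$ has the form $ay+\beta y^j+O(y^{j+1})$, where $j\ge2$. The semigroup acts on the coordinates $y+\xi y^j$ modulo $y^{j+1}$ by $\xi\mapsto a^{j-1}\xi+\beta/a$, and $u$ is expanding. By Lemma \ref{ping} we can remove every $\beta$ at once. By induction we find a formal coordinate in which $\varphi(y)=ay$ for all elements.

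Write $c=c_0y^m\exp(\sum_{j\ge1}b_jy^j)$, with $c_0\in k^*$. For each $j$, the maps $\xi\mapsto(a^j\xi+b_j)/e$ define a right action on $\bC$. Choose $J$ with $|a_u|^J>e_u$. For $j\ge J$ this action has a common fixed point by Lemma \ref{ping}, so $b_j$ is determined by $a$ and $e$. An element is therefore determined by the monomial map $(ay,c_0y^mt^e)$ and by the affine maps with $j<J$. So the stabilizer is narrow.
\end{proof}

\subsection{Invariant valuations}
Let $K=\bC(x,y)$. A \emph{compactification} is a surface obtained from $\bP^2$ by blowing up points at infinity. Its \emph{primes} are the components of the boundary, and they are rational curves. A valuation at infinity is \emph{divisorial} if it is proportional to $\ord_E$ for a prime $E$. It is \emph{irrational} if it is monomial, with rationally independent weights, in local equations of two primes that meet. Valuations of these two kinds are called \emph{quasimonomial}. We put $s_*v=v\circ s^*$.

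\begin{prop}\label{qm}
Let $T$ be a semigroup of dominant polynomial maps over $k$, and let $v$ be quasimonomial. Suppose that $s_*v=\lambda(s)v$ for all $s\in T$, and that $\lambda(u)>1$ for some $u\in T$. Then $T$ has a narrow subsemigroup of finite index.
\end{prop}

\begin{proof}
If $v$ is irrational, let $z,w\in K$ be the local equations above. If $v=\ord_E$, let $z$ be a local equation of $E$, and let $w$ restrict to a coordinate on $E\simeq\bP^1$. In both cases $v$ is monomial on $\bC[z,w]$, and $\bC(z,w)$ is $v$-adically dense in $K$.

The initial forms of $s^*z$ and $s^*w$ define a dominant map $\bar s$, and $s\mapsto\bar s$ is a homomorphism. In the irrational case $\bar s$ is a monomial map. In the divisorial case it is a map as in Lemma \ref{fibered}, with $e=\lambda(s)$. So it suffices to show that $s\mapsto\bar s$ is injective.

For $\bar s=\bar s'$, put
\[
\varepsilon_1=\frac{s^*z}{s'^*z}-1,\qquad\varepsilon_2=\frac{s^*w}{s'^*w}-1,\qquad\delta(s,s')=\min\{v(\varepsilon_1),v(\varepsilon_2)\}>0.
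\]
The function $\delta$ satisfies the ultrametric inequality, and it is infinite only when $s=s'$. For $g\in T$ we claim that
\begin{equation}\label{delta}
\delta(sg,s'g)=\lambda(g)\,\delta(s,s'),\qquad\delta(gs,gs')=\delta(s,s').
\end{equation}
The first equality is clear. For the second, every $\phi\in K^*$ satisfies
\[
\frac{s^*\phi}{s'^*\phi}-1\equiv s'^*\Big(\frac{z\,\partial_z\phi}{\phi}\Big)\varepsilon_1+s'^*\Big(\frac{w\,\partial_w\phi}{\phi}\Big)\varepsilon_2
\]
modulo terms of value at least $2\delta(s,s')$. This holds for polynomials in $z,w$ by Taylor's formula, then for their quotients, and then on $K^*$ by density. Apply it to $g^*z$ and $g^*w$. The matrix of coefficients has entries of nonnegative value. Its determinant has value $0$, because the logarithmic Jacobian of the dominant map $\bar g$ is nonzero in characteristic $0$. This proves \eqref{delta}.

Suppose now that $s\ne s'$ and $\bar s=\bar s'$. Multiplying on the right by a power of $u$, we may assume $\lambda(s)>1$. By \eqref{delta}, changing the letter in position $i$ of a word in $s,s'$ gives two words with $\delta$ equal to $\lambda(s)^i\delta(s,s')$. These numbers are distinct. So two distinct words of the same length have finite $\delta$, and $s,s'$ is a free pair. This is a contradiction.
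\end{proof}

\subsection{Skew products}

\begin{prop}\label{skew}
A finitely generated semigroup $\cS$ of dominant polynomial maps $(x,y)\mapsto(P(x),Q(x,y))$ has polynomially bounded growth.
\end{prop}

\begin{proof}
By Proposition \ref{transfer}, it suffices to find a narrow subsemigroup of finite index. The divisorial valuation $v=-\deg_y$ satisfies $s_*v=(\deg_yQ)v$. By Proposition \ref{qm}, we may therefore assume that $Q=c(x)y+b(x)$ for all elements.

Suppose that some $P$ has degree greater than $1$. As in Lemma \ref{rigid}, there is a formal coordinate $z$ at $x=\infty$ in which every $P$ becomes $z\mapsto\zeta z^d$. Let $c_0z^m$ be the leading term of $c$. Then $\cS$ acts on $1+zk[[z]]$ by $U\mapsto U(\zeta z^d)\,c/(c_0z^m)$, and the elements with $d>1$ are contractions. If $U$ is the common fixed point, the coordinates $z$ and $w=Uy$ put $\cS$ in the form of Lemma \ref{triangular}.

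Suppose from now on that the maps $P$ form a semigroup $\Phi$ of affine maps. If $\Phi$ is finite, the elements with $P=\id$ have finite index, and they are affine maps over the field $k(x)$, which embeds in $\bC$. If every $c$ is constant, then $\cS$ has bounded degree. In the remaining case we show that $s$ is determined by $P$ and the leading term of $c$. These data give an affine map and a monomial map, so $\cS$ will be narrow.

Let $s,s'$ share these data. There is $u\in\cS$ such that $\varphi=P_sP_u$ has infinite order. Otherwise $\Phi$ would be a finitely generated torsion group of affine maps, hence finite. Put $r=c_{s'u}/c_{su}$. A relation between $su$ and $s'u$ gives $\prod_i(r\circ\varphi^i)^{\varepsilon_i}=1$, with $\varepsilon_i\in\{0,\pm1\}$ not all zero. So $r$ has no zero or pole on any infinite orbit of $\varphi$. As $\varphi$ has at most one periodic point in $\bC$ and $r(\infty)=1$, we get $r=1$. Thus $c=c'$.

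Multiplying on the right, we may now assume $m=\deg c>0$. Suppose $b-b'$ is nonzero, of degree $j$. The difference of two words of length $n$ is a sum of terms of the distinct degrees $j+m(n-1-i)$, one for each position $i$ where the words differ. This gives a free pair, so $s=s'$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{main-sec}

In this section $\cS$ is a finitely generated semigroup of dominant polynomial maps with no free pair. We write $Js$ for the Jacobian determinant and $\lambda_1(s)=\lim(\deg s^n)^{1/n}$. One always has $\lambda_2\le\lambda_1^2$.

\subsection{Valuations at infinity}
We recall what we need from \cite[Sections 1, 2 and Appendix A]{FJ11}, which builds on \cite{FJ07} and \cite{BFJ}.

\smallskip\noindent(V1) The valuations on $\bC[x,y]$ with $\min\{v(x),v(y)\}=-1$ form a compact tree for the pointwise order and topology. Its root is $-\deg$, and $v\wedge w$ denotes the infimum. The skewness $\alpha$ is strictly decreasing and upper semicontinuous. The thinness $A$ is strictly increasing. Both are continuous on segments. The set $\cV_1=\{\alpha\ge0,\ A\le0\}$ is a compact subtree containing the root. Each of its points is quasimonomial or \emph{infinitely singular}. An infinitely singular valuation is an end of the tree, with residue field $\bC$ and value group contained in $\bQ$. A quasimonomial $v\in\cV_1$ with $\alpha(v)=0$ is a \emph{pencil valuation}: in suitable polynomial coordinates it is proportional to $-\deg_y$. Maps fixing it up to scale are skew products in those coordinates.

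\smallskip\noindent(V2) Put $d(s,v)=-\min\{v(s^*x),v(s^*y),0\}$. Where this is positive, put $s_\bullet v=s_*v/d(s,v)$. Then $d(s,\cdot)>0$ on $\cV_1$, the set $\cV_1$ is invariant, and on it
\begin{equation}\label{thin}
d(s,v)\,A(s_\bullet v)=A(v)+v(Js).
\end{equation}

\smallskip\noindent(V3) The $L^2$ classes at infinity form a Hilbert space $\mathbf H$ with an intersection form of signature $(1,\infty)$. It contains the class $\cL$ of a line, and $\cL^2=1$. Each $s$ gives bounded adjoint operators $s^*,s_*$ with
\[
s^*\beta\cdot s^*\beta'=\lambda_2(s)\,\beta\cdot\beta',\qquad s^*\cL\cdot\cL=\deg s .
\]
There is a weakly continuous injection $v\mapsto Z_v$ of $\cV_1$ into $\mathbf H$ such that
\[
Z_{-\deg}=\cL,\qquad Z_v\cdot Z_w=\alpha(v\wedge w),\qquad s_*Z_v=d(s,v)Z_{s_\bullet v}.
\]

\smallskip\noindent(V4) Let $\cC=\{\beta:\beta^2\ge0,\ \beta\cdot\cL>0\}$. Suppose $\lambda_2(f)<\lambda_1^2$, where $\lambda_1=\lambda_1(f)$. Then there are an \emph{eigenvaluation} $\nu\in\cV_1$ and a class $\theta\in\cC$ with $f_*\nu=\lambda_1\nu$, $f^*\theta=\lambda_1\theta$, $\theta^2=0$, and $\theta\cdot Z_\nu=1$. Moreover
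\[
\lambda_1^{-n}f^{n*}\beta\to(\beta\cdot Z_\nu)\theta,\qquad\lambda_1^{-n}f^n_*\beta\to(\beta\cdot\theta)Z_\nu
\]
in norm, uniformly on bounded sets.

\smallskip
We note two consequences of the signature. Two classes in $\cC$ have positive product unless they are isotropic and proportional. Also, $s^*s_*/\lambda_2(s)$ is the orthogonal projection onto $s^*\mathbf H$, whose orthogonal complement is negative definite. Hence
\begin{equation}\label{push}
(s_*\beta)^2\ge\lambda_2(s)\beta^2,\quad\text{with equality if and only if } s^*s_*\beta=\lambda_2(s)\beta .
\end{equation}

\subsection{Rigid germs}
For a boundary point $p$ of a compactification, let $U(p)$ be the open set of normalized valuations centered at $p$. We call $p$ \emph{free} if it lies on only one prime. A map $s$ lifts to a holomorphic germ sending $p$ to $p'$ exactly when $s_\bullet$ is defined on $U(p)$ and maps it into $U(p')$.

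We say that $s$ is \emph{rigid from $p$ to $p'$} if, in addition, the closure of $\{Js=0\}$ misses $p$. Since $s$ is polynomial, the local equations of the primes at $p'$ then pull back to units times monomials in the local equations of the primes at $p$. The Jacobian of the germ has the same form. Compositions of rigid germs are rigid.

For nondivisorial $\nu\in\cV_1$, let $p_0,p_1,\dots$ be its centers under successive blowups. For $\nu$ given by a prime $E$, and a chosen point $y\in E$, let $p_j$ be the point over $y$ on the strict transform of $E$ after $j$ successive blowups of that point. In both cases every neighborhood of $\nu$ contains $U(p_j)$ for large $j$. Also, for large $j$, a given curve of $\bC^2$ misses $p_j$, and a given rational map to a projective surface is holomorphic at $p_j$. By continuity of $s_\bullet$,
\begin{equation}\label{deep}
\text{if } s_\bullet\nu\in U(p'), \text{ then $s$ is rigid from $p_j$ to $p'$ for all large $j$.}
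\end{equation}

\begin{lem}\label{infsing}
Let $\nu\in\cV_1$ be infinitely singular, with $s_*\nu=\lambda\nu$.
\begin{enumerate}
\item For $v<\nu$ close to $\nu$, we have $d(s,v)=\lambda$, $s_\bullet v\le\nu$, and
\[
A(\nu)-A(s_\bullet v)=\lambda^{-1}\big(A(\nu)-A(v)\big).
\]
\item If $\lambda>1$, there is a free point $p=p_j$ such that $s$ is rigid from $p$ to $p$. For each $j'$ and all large $m$, the map $s^m$ is rigid from $p$ to $p_{j'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Infinitely many $p_j$ are free. For these, $U(p_j)=\{v:v\wedge\nu>\nu_j\}$, where $\nu_j$ is the valuation of the prime through $p_j$, and the $\nu_j$ increase to $\nu$. For large $j$ the functions $d(s,v)$ and $v(Js)$ are constant on $U(p_j)$. Then $s_\bullet=s_*/\lambda$ preserves the order there, and (1) follows from \eqref{thin}.

If $\lambda>1$ and $v\in U(p_j)$, then $s_\bullet^mv\ge s_\bullet^m(v\wedge\nu)$. By (1), the right side increases to $\nu$, uniformly in $v$. This gives (2).
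\end{proof}

\subsection{Semigroups with an element satisfying $\lambda_2<\lambda_1^2$}
Let $f\in\cS$ be such an element, and let $\nu$ and $\theta$ be as in (V4).

\begin{prop}\label{absorb}
Suppose that $\nu$ is quasimonomial. Let $s\in\cS$, and suppose that $v_n=(f^ns)_\bullet\nu$ converges to $\nu$. Then $v_n=\nu$ for large $n$.
\end{prop}

\begin{proof}
Assume that $v_n\ne\nu$ for all $n$. We are free to replace $f$ by an iterate. We reach a contradiction if we find $b\in\cS$ and a free point $p$ such that
\begin{enumerate}
\item[(a)] the maps $bf^i$, $i\ge0$, are rigid from $p$ to $p$, and the semigroup $T$ they generate satisfies the hypotheses of Lemma \ref{rigid};
\item[(b)] the sets $f^i_\bullet U(p)$ are pairwise disjoint.
\end{enumerate}
Indeed, $T$ is then narrow. By Lemma \ref{multiple}, there are more than $\lambda_2(b)$ indices $i$, and elements $t_i\in T$, for which the maps $bf^it_i$ coincide. But the maps $f^it_i$ are distinct by (b).

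If $\nu$ is given by a prime $E$, then $f$ induces a nonconstant map $\varphi:E\to E$. On any compactification containing $E$, the valuations whose center is contained in $E$ form a neighborhood of $\nu$. We may resolve the indeterminacies of $f$ along $E$. It follows that, for large $n$, the center of $v_n$ is a point $y_n\in E$ and $y_{n+1}=\varphi(y_n)$.

\smallskip
\textbf{Case I. $\nu$ is divisorial and the sequence $y_n$ is not eventually periodic.}
For some $n_1$ and all $n\ge n_1$, the point $y_n$ is free and $f$ is rigid from $y_n$ to $y_{n+1}$. The map $f^{n_1}s$ contracts $E$ to $y_{n_1}$. So it is rigid from $y$ to $y_{n_1}$ for all but finitely many $y\in E$. Choose $n\ge n_1$ such that this holds for $y_n,y_{n+1},\dots$, and put $p=y_n$ and $b=f^ns$. Then each $bf^i$ is rigid from $p$ to $p$. The map $b$ contracts $E$, and $f$ pulls back a local equation of $E$ to its $\lambda_1$-th power times a unit. This gives (a). Property (b) holds because $f^i_\bullet U(p)\subset U(y_{n+i})$.

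\smallskip
\textbf{Case II. $\nu$ is irrational, or $\nu$ is divisorial and $y_n$ is eventually periodic.}
In the divisorial case we pass to an iterate so that $y_n=y$ for large $n$. Consider the sequence $p_j$ attached to $\nu$, or to $(E,y)$. After reindexing, $p_0$ lies on two primes, with local equations $z,w$, and $\nu$ is monomial in $z,w$. In the divisorial case we take $E=\{z=0\}$.

Call $(v(z),v(w))$ the \emph{weight} of $v$. Then $U(p_j)$ consists of those $v\in U(p_0)$ whose weight, up to scale, lies in an open interval $I_j$. These intervals shrink to the weight of $\nu$, which is an endpoint in the divisorial case. For each $j$ we have $v_n\in U(p_j)$ for large $n$.

For large $j$, the map $f$ is rigid from $p_j$ to $p_0$. It therefore acts on the weights of $U(p_j)$ by an integer matrix $M$. The weight of $\nu$ is an eigenvector with eigenvalue $\lambda_1$. We have $\det M\ne0$. In the irrational case this is because the image of $M$ contains an irrational direction. In the divisorial case $M$ is triangular, with diagonal entries $\lambda_1$ and the local degree of $\varphi$ at $y$.

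Moreover, $|\det M|$ is the ramification index of $f$ at any irrational valuation in $U(p_j)$ that is monomial in $z,w$. Hence $|\det M|\le\lambda_2(f)<\lambda_1^2$. After replacing $f$ by $f^2$, the other eigenvalue lies in $(0,\lambda_1)$. So we can fix $q=p_j$ such that $f$ is rigid from $q$ to $q$, and such that, for each $j'$, the map $f^m$ is rigid from $q$ to $p_{j'}$ when $m$ is large.

Choose $n$ with $v_n\in U(q)$. By \eqref{deep}, the map $b=f^nsf^m$ is rigid from $q$ to $q$ for large $m$, and $b_\bullet\nu=v_n$. From now on $z,w$ denote local equations of the primes at $q$, and $M,N$ denote the exponent matrices of $f,b$ in these coordinates.

Suppose $\det N\ne0$. Then $\langle f,b\rangle$ acts on $\bP^1(\bR)$ through exponent matrices, and the weight of $v_n$ lies in the basin of $M$. By Lemma \ref{ping}, the weights of $v_n$ and $\nu$ are proportional. In the divisorial case this is impossible, since $v_n(w)>0=\nu(w)$. In the irrational case it forces $v_n=\nu$, since a valuation with irrational weight is monomial.

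Hence $N$ has rank one. Its image is spanned by a vector $r=(r_1,r_2)$ of coprime positive integers, and $b^*(z^{r_2}/w^{r_1})$ is a unit at $q$. So $b$ is rigid from $q$ to a free point $p$ on the prime over $q$ with weight $r$. Each $bf^i$ is then rigid from $p$ to $p$.

Let $z'$ be a local equation of this prime at $p$. The maximal ideal at $q$ pulls back into $(z')$, so $b^*\fm_p\subset(z')$. Write $b^*z'=z^{e_1}w^{e_2}\cdot\text{unit}$ at $q$. The vector $(e_1,e_2)$ pairs positively with the weight of $\nu$, because $v_n(z)>0$. Thus $(bf^i)^*z'$ vanishes to order $(e_1,e_2)\cdot M^ir$, which tends to infinity. This gives (a).

Finally, the valuations in $f^i_\bullet U(p)$ have weight proportional to $M^ir$. These directions converge to that of $\nu$, which differs from $r$, and $M$ is invertible. So they are pairwise distinct, which gives (b).
\end{proof}

\begin{lem}\label{left}
Suppose that $v\in\cV_1$ is infinitely singular, that $Z_v$ is proportional to $\theta$, and that $s_\bullet v=v$ for all $s\in\cS$. Then left multiplication by any $h\in\cS$ is at most $D$-to-one on $\cS$, where $D$ is the number of roots of unity in $k$.
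\end{lem}

\begin{proof}
By (V4), $v$ is the only point of $\cV_1$ with $d(f^n,v)=o(\lambda_1^n)$. So it is invariant under $\Aut(\bC/k)$, acting on coefficients. Let $\Gamma\subset\bQ$ be its value group.

Suppose $hs=hs'$. Then $s$ and $s'$ scale $v$ by the same factor. For $\phi\in K^*$, let $\chi(\phi)\in\bC^*$ be the residue of $s'^*\phi/s^*\phi$. It depends only on $v(\phi)$, so $\chi$ is a character of $\Gamma$. It is trivial on the finite index subgroup $v(h^*K^*)$, so its values are roots of unity. They lie in $k$, by invariance under $\Aut(\bC/k)$. As $\Gamma/D\Gamma$ is cyclic, there are at most $D$ such characters.

It remains to show that $s=s'$ if $\chi$ is trivial. Extend $s^*$ and $s'^*$ to the henselization of $K$ at $v$. They agree on the henselization $K'$ of $h^*K$. The residue field is $\bC$ and $\Gamma/v(h^*K^*)$ is cyclic, say of order $e$. So the henselization of $K$ equals $K'(\pi)$ for some $\pi$ with $\pi^e\in K'$. Then $s'^*\pi/s^*\pi$ is a root of unity with residue $1$, and hence equals $1$.
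\end{proof}

\begin{prop}\label{lox}
If some $f\in\cS$ satisfies $\lambda_2(f)<\lambda_1(f)^2$, then $\cS$ has polynomially bounded growth.
\end{prop}

\begin{proof}
By Proposition \ref{skew} we may assume that $\cS$ fixes no pencil valuation. We first prove the following statement.

\begin{enumerate}
\item[$(*)$] For each neighborhood $U$ of $\nu$ there is $D$ with this property. For each finite $B\subset\cS$ there is a set $F$ satisfying (L1), such that every $s\in B$ has $(hs)_\bullet\nu\in U$ for some $h\in F$. If $\nu$ is quasimonomial, we can require $(hs)_\bullet\nu=\nu$.
\end{enumerate}

The semigroup acts injectively on the rays of $\cC$ by pullback. By (V4), the basin of $f$ contains every ray with $\beta\cdot Z_\nu>0$. By Lemma \ref{ping}, each $s^*\theta$ is proportional to $\theta$ or orthogonal to $Z_\nu$. In the second case it is proportional to $Z_\nu$.

Suppose that the second case occurs for some $s_0$. Then the orbit of the ray of $\theta$ consists of the rays of $\theta$ and $Z_\nu$, and $\cS$ permutes them. An element $s$ fixing both has $s_*Z_\nu$ proportional to $s_*s^*Z_\nu$, so $s_\bullet\nu=\nu$. Thus $(*)$ holds with $F=\{f,s_0\}$.

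Suppose instead that $\cS$ fixes the ray of $\theta$. The function $G(v)=Z_v\cdot\theta$ is continuous and nonnegative on $\cV_1$. Its zero set and the complement are both invariant, and $G(\nu)=1$. By (V4), $f^n_\bullet v\to\nu$ whenever $G(v)>0$, uniformly on compact subsets of $\{G>0\}$. In particular $(f^ns)_\bullet\nu\to\nu$ for all $s\in\cS$. If $\nu$ is quasimonomial, this sequence is eventually equal to $\nu$ by Proposition \ref{absorb}. There are two possibilities.

If $G$ vanishes at some $v\in\cV_1$, then $Z_v$ is proportional to $\theta$. So $v$ is the only zero, it is fixed by $\cS$, and $\alpha(v)=0$. By (V1) it is infinitely singular. Lemma \ref{left} now gives $(*)$ with $F=\{f^n\}$, where $n$ depends on $B$.

If $G>0$ on $\cV_1$, first shrink $U$ so that it contains no preimage of $\nu$ under $f_\bullet$ other than $\nu$. This is possible because a valuation has finitely many extensions to a finite field extension. By compactness there is $n_0$ with $f^n_\bullet\cV_1\subset U$ for all $n\ge n_0$. If $v\in\cV_1$ and $f^n_\bullet v=\nu$ for some $n$, then descending induction gives $f^{n_0}_\bullet v=\nu$. So $(*)$ holds with $F=\{f^{n_0}\}$.

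By Proposition \ref{transfer}, it remains to find a large narrow subsemigroup. If $\nu$ is quasimonomial, Proposition \ref{qm} gives a narrow subsemigroup of finite index in the stabilizer of $\nu$. By $(*)$ it is large in $\cS$.

If $\nu$ is infinitely singular, take $p=p_j$ as in Lemma \ref{infsing}(2) for $f$. Let $T$ be the set of elements of $\cS$ that are rigid from $p$ to $p$, and let $z$ be a local equation of the boundary at $p$. We have $f^*z=z^{\lambda_1}\cdot\text{unit}$. A high iterate of $f$ factors through the blowup of $p$, so it pulls $\fm_p$ back into $(z)$. Hence $T$ is narrow by Lemma \ref{rigid}. If $(hs)_\bullet\nu\in U(p)$, then $hsf^m\in T$ for large $m$, by \eqref{deep} and Lemma \ref{infsing}(2). So $T$ is large, by $(*)$ with $U=U(p)$.
\end{proof}

\subsection{Semigroups all of whose elements satisfy $\lambda_2=\lambda_1^2$}
Write $\lambda(s)=\sqrt{\lambda_2(s)}$.

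\begin{prop}\label{common}
If $\lambda_1(s)=\lambda(s)$ for all $s\in\cS$, then there is $v\in\cV_1$ with $s_*v=\lambda(s)v$ for all $s\in\cS$.
\end{prop}

\begin{proof}
The operators $\tilde s=s^*/\lambda(s)$ are isometric embeddings of the hyperbolic space $\{\beta\in\cC:\beta^2=1\}$ into itself. We have $\cosh\operatorname{dist}(\cL,\tilde s\cL)=\deg s/\lambda(s)$, so every $\tilde s$ has translation length $0$.

\smallskip
\textbf{Case I. The orbit of $\cL$ is unbounded.}
Add to $\mathbf H$ a negative definite Hilbert space of sufficiently large dimension, and extend each generator to a bijective isometry of the sum. The semigroup generated by these extensions is unbounded and has no loxodromic element. By \cite[Theorem 6.2.3]{DSU}, such a semigroup has a common neutral fixed point on the boundary. That is, it fixes an isotropic vector $\theta$, which we normalize by $\theta\cdot\cL=1$.

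Choose $s_n$ with $\deg s_n/\lambda(s_n)\to\infty$, and put $\beta_n=s_n^*\cL/\deg s_n$. Then $\beta_n\cdot\cL=1$, while $\beta_n^2\to0$ and $\beta_n\cdot\theta\to0$. So $\beta_n\to\theta$, and $\theta\in\mathbf H$. The continuous function $v\mapsto Z_v\cdot\theta$ takes the value $\lambda(s_n)/\deg s_n$ at $(s_n)_\bullet(-\deg)$. Hence it vanishes at some $v\in\cV_1$, and then $Z_v=\theta$. Since $s_*\theta=s_*s^*\theta/\lambda(s)=\lambda(s)\theta$, we are done.

\smallskip
\textbf{Case II. The orbit of $\cL$ is bounded.}
Let $\omega$ be the circumcenter of the orbit. Each $\tilde s$ maps the orbit onto a subset of itself with the same circumradius. By uniqueness of circumcenters, $\tilde s\omega=\omega$.

Put $G(v)=Z_v\cdot\omega>0$ and $\psi=\alpha/G^2$. The function $\psi$ is upper semicontinuous on $\cV_1$, so it attains a positive maximum on a compact set $X$. By \eqref{push} we have $\psi(s_\bullet v)\ge\psi(v)$. So $X$ is invariant, and $s^*s_*Z_v=\lambda_2(s)Z_v$ for $v\in X$.

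The formula
\[
\varrho(v,w)=\log\frac{\alpha(v\wedge w)^2}{\alpha(v)\alpha(w)}=\log\frac{(Z_v\cdot Z_w)^2}{Z_v^2\,Z_w^2}
\]
makes $\cV_1\cap\{\alpha>0\}$ an $\bR$-tree. It is the analog of the angular distance of \cite{GR}. On $X$ the function $\alpha$ is continuous, being a constant times $G^2$. So $v\mapsto Z_v$ is norm continuous on $X$, and $X$ is compact for $\varrho$.

For $v\in X$ and $\alpha(w)>0$ we have $s_*Z_v\cdot s_*Z_w=\lambda_2(s)Z_v\cdot Z_w$. With \eqref{push}, this gives $\varrho(s_\bullet v,s_\bullet w)\le\varrho(v,w)$, with equality if $w\in X$. An isometric embedding of a compact metric space into itself is onto, so $s_\bullet X=X$. Let $c$ be the midpoint of a diameter of $X$. It is the unique point of the tree minimizing $\max_{v\in X}\varrho(v,\cdot)$, and $s_\bullet c$ also minimizes this function. Thus $s_\bullet c=c$. Pairing with $\omega$ gives $d(s,c)=\lambda(s)$.
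\end{proof}

We can now finish the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{lox} we may assume that Proposition \ref{common} applies. Let $v$ be the valuation it provides.

Suppose that $v$ is infinitely singular. Let $w<v$ be close to $v$, and let $s$ be a generator. Since $\lambda(s)\ge1$, Lemma \ref{infsing}(1) gives $w\le s_\bullet w\le v$ and $d(s,w)=\lambda(s)$. By \eqref{push} we have $\alpha(s_\bullet w)\ge\alpha(w)$, so $s_\bullet w=w$. Replacing $v$ by $w$, we may assume that $v$ is quasimonomial.

If $\alpha(v)=0$, then Proposition \ref{skew} applies. If $\lambda(s)>1$ for some $s$, then Propositions \ref{qm} and \ref{transfer} apply. Otherwise $Z_v^2>0$, and $s^*\cL\cdot Z_v=1$ for all $s$. This bounds $\deg s=s^*\cL\cdot\cL$. So $\cS$ is narrow, and Proposition \ref{transfer} applies again.
\end{proof}

\section{Proof of Theorem \ref{all}}\label{all-sec}

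We first recall why dominance is needed in Theorem \ref{main}. The example is due to Okni\'nski; see \cite{Ok,Nat}.

\begin{example}\label{ex}
Let $u(x,y)=(x+y,y)$ and $e(x,y)=(x,x)$. Then $eu^{m-1}e=me$ for $m\ge1$. A word of length at most $n$ is a power of $u$ or equals $c\,u^aeu^b$, where $a,b\le n$ and $c$ is the product of the parts of a partition of an integer at most $n$. So the growth is subexponential, and there is no free pair. Taking the parts to be distinct primes shows that the growth is not polynomially bounded.
\end{example}

\begin{proof}[Proof of Theorem \ref{all}]
Let $\cS_1$ be the monoid generated by the dominant generators. It has polynomially bounded growth by Theorem \ref{main}. Each remaining generator factors as $g_i=\gamma_i\pi_i$, with polynomial maps $\pi_i:\bC^2\to\bC$ and $\gamma_i:\bC\to\bC^2$. Here $\gamma_i$ is either constant or the normalization of the image curve.

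Form a directed graph whose vertices are the indices $i$. For $s\in\cS_1$, draw an edge from $i$ to $i'$ with \emph{label} $\pi_is\gamma_{i'}\in k[t]$, provided that this polynomial is nonconstant. The \emph{weight} of the edge is one more than the word length of $s$. There are $O(W^C)$ edges of weight at most $W$, for some $C\geq1$. The label of a path is the composition of the labels of its edges.

A word involving some $g_i$ has the form
\[
s_0\,\gamma_{i_1}\,(\pi_{i_1}s_1\gamma_{i_2})\cdots(\pi_{i_{m-1}}s_{m-1}\gamma_{i_m})\,\pi_{i_m}s_m,\qquad s_j\in\cS_1 .
\]
If one of the bracketed factors is constant, the word is determined by what precedes the first such factor, together with that factor. So, up to a polynomial factor, it suffices to count the labels of paths of weight at most $n$. A path consists of boundedly many single edges and boundedly many paths inside strongly connected components. We may therefore work in one component, and fix a vertex $i$ in it.

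The labels of loops at $i$ form a semigroup $T$, and $T$ has no free pair. Indeed, such a label is $q=\pi_i\sigma\gamma_i$ with $\sigma\in\cS\cup\{\id\}$. We have $(g_i\sigma)\gamma_i=\gamma_iq$, and $\gamma_i$ is generically injective. So relations in $\cS$ give relations in $T$.

We claim the following. After each edge is given one of boundedly many colors, depending on its place in the path, the label of a path is determined up to boundedly many choices by the multiset of its colored edges.

Suppose that $T$ has an element of degree greater than $1$. As in Lemma \ref{rigid}, all its elements become $\zeta z^d$ in one formal coordinate at infinity. By Lemma \ref{ping}, the maps $\xi\mapsto d\xi+\ell(\zeta)$ have a common fixed point. So $T$ has boundedly many elements of each degree. Completing paths to loops by fixed connecting paths is boundedly finite-to-one on labels. Hence there are boundedly many labels of each degree, and the multiset of edges determines the degree.

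Otherwise all labels in the component are affine, and the group $\Gamma$ generated by $T$ is virtually abelian. For if all multipliers are roots of unity, then the translations have finite index. If some element of $T$ has a multiplier of infinite order, then by Theorem \ref{OS} every element of $T$ fixes its fixed point. Using fixed connecting paths, we identify edge labels with elements of $\Gamma$. Let $r_0=1$, and let $r_j$ be the chosen representative of $q_1\cdots q_j$ modulo an abelian normal subgroup of finite index. Then
\[
q_1\cdots q_m=\Big(\prod_{j=1}^m r_{j-1}q_jr_j^{-1}\Big)r_m ,
\]
and the factors in the product commute. Coloring the $j$-th edge by $r_{j-1}$ proves the claim.

Finally we count multisets of total weight at most $n$. Put $W=n^{1/(C+1)}$. There are $(n+1)^{O(W^C)}$ choices for the edges of weight at most $W$. There are at most $n/W$ other edges, with $O(n^C)$ choices for each. The total is $\exp(O(n^{C/(C+1)}\log n))$, as required.
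\end{proof}

\section{Further directions}\label{further}

The most general statement one could hope for is the following. We have neither a proof nor a counterexample.

\begin{quest}
Let $\cS$ be a finitely generated semigroup of dominant rational self-maps of a complex variety. If $\cS$ contains no nonabelian free semigroup, must it have polynomially bounded growth?
\end{quest}

Our argument does not settle this even for surfaces. The action on hyperbolic space is still available there, but a rational map need not have an attracting valuation. For polynomial maps of $\bC^3$, the analog of Proposition \ref{qm} leads to rational maps of surfaces. A more accessible case may be that of affine surfaces, where Abboud \cite{Abboud} has constructed eigenvaluations.

\begin{quest}
Does Theorem \ref{main} hold in positive characteristic?
\end{quest}

We used characteristic $0$ to extract roots and integrate in Lemma \ref{rigid}, to find a repelling point in Lemma \ref{onedim}, and to exclude wild ramification in \eqref{delta} and Lemma \ref{left}.

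\end{document}
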